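\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\V}{\textup{Vol}(4_1)}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{center}
{\Large\textbf{The pointwise regularity and the multifractal spectrum of Zagier's function}}

\vspace{4mm}

{\footnotesize \textbf{Keywords}: quantum modular forms, Kashaev invariant, H\"older exponent, multifractal analysis, continued fractions. \textbf{Mathematics Subject Classification (2020)}: 57K16, 11J70, 26A16, 28A80, 37D35.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

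\begin{abstract}
Let $J$ be the Kashaev invariant of the figure-eight knot, viewed as a function on $\mathbb{Q}$. Zagier predicted that $h(x)=\log (J(x)/J(1/x))$ is continuous, but in general not differentiable, at the irrationals. Aistleitner and Borda proved continuity at irrationals with unbounded partial quotients. We determine the exact regularity of $h$ at every irrational, by giving a necessary and sufficient condition for a pointwise H\"older estimate of any non-integer order. We then find the Hausdorff dimension of the set of points with any prescribed H\"older exponent $s$. This dimension equals $s$ on an initial interval, and tends to $1$ at an exponential rate determined by the hyperbolic volume of the knot. In particular, $h$ has Taylor expansions of all orders almost everywhere, and we obtain the exact dimension of the set where it is not differentiable. We also show that $h$ has unbounded variation on every interval, but locally finite $\gamma$-variation for every $\gamma>1$.
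\end{abstract}

\section{Introduction}

The Kashaev invariants of a knot, together with their Galois conjugates, define a function on the rationals. The volume conjecture ties the growth of this function to hyperbolic geometry, and its behavior under the modular group was one of the examples which led Zagier \cite{ZA} to the notion of a quantum modular form. For the figure-eight knot $4_1$, the value at a reduced fraction $p/q$ is
\[ J(p/q)=\sum_{N=0}^{q-1}P_N(p/q)^2, \qquad \textrm{where } P_N(x)=\prod_{n=1}^N|2\sin (\pi nx)| . \]
The function $J$ is even and $1$-periodic. Andersen and Hansen \cite{AH} proved that
\begin{equation}\label{volume}
J(1/N)\sim 3^{-1/4}N^{3/2}e^{vN}, \qquad \textrm{where } v:=\frac{\V}{2\pi}=2\int_0^{5/6}\log (2\sin (\pi x))\dd x .
\end{equation}

Zagier considered the function
\[ h(x)=\log \frac{J(x)}{J(1/x)}, \qquad x\in \mathbb{Q}\setminus\{0\}, \]
which by symmetry is determined by its restriction to $(0,1)$. His computations suggested that $h$ jumps at every rational, and that it is continuous but in general not differentiable at the irrationals. The modularity conjecture for $4_1$, proved by Bettin and Drappeau \cite{BD} and by Garoufalidis and Zagier \cite{GZ1}, describes $h$ along certain sequences which converge to a rational. For irrational $\alpha$, Aistleitner and Borda \cite{AB} proved that $\lim_{x\to\alpha}h(x)$ exists if the partial quotients of $\alpha$ are unbounded. See \cite{BO} for an analogue concerning sums of fractional parts.

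In this paper we go from the existence of the limit to the exact order of smoothness, with no assumption on $\alpha$. We write $f\in C^s(\alpha)$ if $f(x)=Q(x)+O(|x-\alpha|^s)$ as $x\to\alpha$ with some polynomial $Q$. The pointwise H\"older exponent $\hol (f,\alpha)\in[0,\infty]$ is the supremum of all such $s$.

As a preliminary step we will show that $h$ has a limit at every irrational, and one-sided limits $h(r\pm)$ at every rational $r\in(0,1)$. We extend $h$ to $(0,1)$ by taking limits at the irrationals, and keep its values at the rationals. These isolated values affect the regularity, so we also consider the right-continuous version $h^*(x):=h(x+)$. Let
\[ \Delta(r):=\max_{\pm}|h(r)-h(r\pm)| . \]

\begin{thm}\label{th1}
Let $\alpha\in(0,1)$ be any irrational, with convergents $p_k/q_k$, and let $J_k=J(p_k/q_k)$. Let $s>0$, $s\notin\mathbb{N}$.
\begin{enumerate}
\item[(i)] We have $h^*\in C^s(\alpha)$ if and only if $q_k^3/J_k^2\ll_{\alpha,s}(q_kq_{k+1})^{-s}$.
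\item[(ii)] We have $h\in C^s(\alpha)$ if and only if $\Delta(r)\ll_{\alpha,s}|r-\alpha|^s$ for all rationals $r\in(0,1)$. This holds whenever
\begin{equation}\label{Sk}
S_k:=\frac{1}{J_k}\sum_{j=0}^k\frac{q_j^3}{J_j}\ll_{\alpha,s}(q_kq_{k+1})^{-s}.
\end{equation}
\end{enumerate}
Consequently,
\[ \hol (h^*,\alpha)=\liminf_{k\to\infty}\frac{2\log J_k-3\log q_k}{\log (q_kq_{k+1})}, \qquad \hol (h,\alpha)=\liminf_{r\to\alpha}\frac{\log\Delta(r)}{\log |r-\alpha|}, \]
and $\frac12\hol (h^*,\alpha)\le \hol (h,\alpha)\le \hol (h^*,\alpha)$.
\end{thm}

For example, at a quadratic irrational we have $\log J_k\sim K\log q_k$ with a constant $K=K(\alpha)$, see \cite{AB2}. The exponent of $h^*$ is then $K-3/2$, and so is that of $h$ if $K\le 3$. The numerical value of $K$ for the golden mean which is implicit in \cite{BD} corresponds to an exponent of about $0.8$.

Our second result gives the Hausdorff dimension of all level sets of the two exponents. For $t\ge 0$ let
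\[ \theta(t):=\inf\bigg\{\sigma\in\mathbb{R}\,:\,\sum_{p/q\in(0,1)}\left(\frac{q^3}{J(p/q)^2}\right)^t q^{-2\sigma}<\infty\bigg\}, \]
the sum being over reduced fractions. Put $d_c(s):=\min\{\theta(t)+(s-c)t : t\ge 0,\ \theta(t)\ge ct\}$, and
\[ d(s):=d_0(s), \qquad D(s):=\max\{d_0(s),d_{3/2}(2s)\} . \]

\begin{thm}\label{th2}
For every $0\le s<\infty$,
\[ \dim\{\alpha:\hol (h^*,\alpha)=s\}=d(s) \qquad \textrm{and} \qquad \dim\{\alpha:\hol (h,\alpha)=s\}=D(s), \]
and the same formulas hold with ``$\le s$'' in place of ``$=s$''. The functions $d$ and $D$ are continuous, strictly increasing and less than $1$. There is a number $s_0\in[1/2,1)$ such that
\[ d(s)=D(s)=s \qquad \textrm{for } 0\le s\le s_0, \]
while $d$ is strictly concave on $[s_0,\infty)$. For all large $s$ we have $D(s)=d(2s-3/2)$ and
\[ 1-d(s)\asymp\exp\left(-\frac{\pi^3s}{6\V}\right), \qquad 1-D(s)\asymp\exp\left(-\frac{\pi^3s}{3\V}\right). \]
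\end{thm}

Thus the volume of the knot can be recovered from the local regularity of $h$. Zagier's prediction on differentiability is correct in the sense of category, and far from correct in the sense of measure.

\begin{cor}\label{cor}
We have $\hol (h,\alpha)=\infty$ for almost every $\alpha$, and $\hol (h,\alpha)=0$ on a residual set. The set where $h$ is not differentiable has Hausdorff dimension exactly $D(1)\in(1/2,1)$. At every badly approximable $\alpha$ we have $h\in C^{1/2}(\alpha)$.
\end{cor}

The slope of the linear part of the spectrum is exactly $1$. This reflects the fact that $h$ lies at the threshold of bounded variation. Following \cite{AB}, we remove the singularity at $0$ by setting $\psi(x)=h(x)-v/x+\frac32\log x$. The $\gamma$-variation of $\psi$ is the supremum of $\sum_i|\psi(y_{i+1})-\psi(y_i)|^\gamma$ over finite increasing sequences $(y_i)$.

\begin{thm}\label{th3}
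Uniformly in reduced fractions $r=p/q\in(0,1)$ we have $h(r-)-h(r+)\asymp q^3/J(r)^2$. The function $\psi$ has finite $\gamma$-variation on $(0,1)$ for every $\gamma>1$. On the other hand, $\psi$, $h$ and $h^*$ have unbounded variation on every subinterval of $(0,1)$.
\end{thm}

In particular $\psi$ is bounded, as conjectured in \cite{AB}.

Our starting point is an exact reciprocity formula (Proposition \ref{recip}). It is a form of the matrix-valued modularity of Garoufalidis and Zagier \cite{GZ1,GZ2}. Its coefficients are the state integral of Andersen and Kashaev \cite{AK} and variants of it like the one in \cite{GGMW}. We include a short proof, which combines a reciprocity law for $P_N$ as in \cite{BD} with a contour integral as in \cite{AH}. The use of jumps to bound H\"older exponents goes back to Jaffard \cite{JA}, and the analysis of the Brjuno function by Jaffard and Martin \cite{JM} is a precedent for Theorems \ref{th1} and \ref{th2}. Spectra with a linear and a strictly concave part occur in the work of Barral and Seuret on heterogeneous ubiquity \cite{BS}, and Lemma \ref{cantor} follows their idea. The exponential approach to dimension $1$ is related to the results of Cesaratto and Vall\'ee \cite{CV} on bounded digit averages.

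Some questions remain open. For integer $s$ we do not characterize the condition $h\in C^s(\alpha)$ at points whose exponent is exactly $s$, although Section \ref{sec_point} contains an exact criterion for differentiability. We do not know whether $\hol(h,\alpha)$ can be expressed through the numbers $J_k$ alone. We have not computed $s_0$, nor the point at which the maximum defining $D$ changes branch.

The paper is organized as follows. In Section \ref{sec_rec} we prove the reciprocity formula and study its coefficients. In Section \ref{sec_gauss} we iterate it along the Gauss map, and in Section \ref{sec_approx} we construct smooth local approximations. Theorems \ref{th1} and \ref{th3} are proved in Section \ref{sec_h}, and Theorem \ref{th2} and Corollary \ref{cor} in Section \ref{sec_spec}.

\section{State integrals and a reciprocity formula}\label{sec_rec}

Let $Tx=\{1/x\}$ be the Gauss map. A \emph{word} is a finite sequence $u=(a_1,\dots,a_k)$ of positive integers, and $|u|=k$ is its length. We write $I(u)$ for the set of irrationals in $(0,1)$ whose partial quotients begin with $u$, and $q(u)$ for the denominator of $[0;a_1,\dots,a_k]$. We set
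\[ J(u):=J([0;a_1,\dots,a_k]), \qquad \Lambda(u):=q(u)^{-3/2}J(u). \]
For the empty word $q=J=\Lambda=1$. When a number $\alpha=[0;a_1,a_2,\dots]$ is given, $q_k,J_k,\Lambda_k$ refer to its first $k$ partial quotients, $S_k$ is as in \eqref{Sk}, and $\delta_k:=|\alpha-p_k/q_k|$. We use the standard facts
\[ q(uu')\asymp q(u)q(u'), \qquad \delta_k\asymp\frac{1}{q_kq_{k+1}}, \qquad \delta_k\le q_k^{-2}, \qquad \frac{\delta_k}{\delta_j}\ll 2^{j-k}\quad (j\le k). \]
Since $P_N(p/q)P_{q-1-N}(p/q)=q$, the inequality of arithmetic and geometric means gives
\begin{equation}\label{trivial}
J(p/q)\ge q^2, \qquad \textrm{that is,} \qquad \Lambda(u)\ge q(u)^{1/2}.
\end{equation}
Implied constants are absolute unless stated otherwise.

\subsection{The double sine function}

For $a,b>0$ and $0<\re t<a+b$ define $F(t)=F(t;a,b)$ by
\begin{equation}\label{Fdef}
\log F(t)=\int_0^\infty\left(\frac{2t-a-b}{abu}-\frac{\sinh ((2t-a-b)u)}{\sinh (au)\sinh (bu)}\right)\frac{\mathrm{d}u}{u}.
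\end{equation}
This is the inverse square of the double sine function. We need the following standard properties; see \cite{KK}, \cite[Section III]{RU1} and \cite[Appendix A]{RU2}. The function $F$ is symmetric in $a,b$ and homogeneous of degree zero in $(t,a,b)$. It extends meromorphically to $\mathbb{C}$, with poles at $-ja-kb$ and zeros at $a+b+ja+kb$ for integers $j,k\ge 0$. All of these have even order, and those at $0$ and $a+b$ are double. Moreover,
\begin{equation}\label{Fshift}
F(t+a)=4\sin^2(\pi t/b)F(t), \qquad F(t)F(a+b-t)=1, \qquad F(a)=a/b,
\end{equation}
and, locally uniformly in $\re t$, $a$ and $b$,
\begin{equation}\label{Fasy}
\log F(t)=-\frac{\pi i}{ab}\left(t-\frac{a+b}{2}\right)^2+O(1) \qquad \textrm{as } \im t\to+\infty .
\end{equation}

For $y>0$ let $\mathcal{C}$ be a contour which runs upwards, is symmetric about the real axis, crosses it in $(0,1)$, and agrees with the line $\re t=-y$ outside a compact set. Write
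\[ \langle g\rangle_y:=\frac{1}{i\sqrt y}\int_{\mathcal C}F(t;1,y)g(t)\dd t, \qquad Z(y):=\langle 1\rangle_y . \]
For $g=1$, $\sin (2\pi t)$ and $\cot (\pi t)$ the integrand decays exponentially by \eqref{Fasy}, and the integral is real. It is a smooth function of $y$, since by \eqref{Fdef} and \eqref{Fshift} the derivatives of $\log F$ with respect to $y$ grow at most polynomially along $\mathcal C$. For $g=1$ and $g=\cot(\pi t)$ the ends of $\mathcal C$ can be moved to any vertical line with $\re t<(1+y)/2$. Symmetry and homogeneity give $Z(1/y)=Z(y)$. Up to normalization, $Z$ is the state integral of $4_1$ from \cite{AK}.

\begin{lem}\label{positive}
We have $Z(y)>0$ for all $y>0$.
\end{lem}

\begin{proof}
Let $F=F(\cdot\,;1,y)$. By \eqref{Fshift} we have $F(y/2)=1/2$ and $F((1+y)/2)=1$, while $F(0+)=\infty$. Hence $F$ has a local minimum at some $t_0\in(0,1+y)$. Let $L$ be the continuation of $\log F$ from $(0,1+y)$ to the upper half-plane $\mathbb H$. Some direction of steepest descent at $t_0$ points into $\mathbb H$. Following it, we obtain a maximal curve $\Gamma$ in $\mathbb H$ on which $L$ is real and strictly decreasing; at a critical point we continue along any descending branch. The curve leaves every compact subset of $\mathbb H$.

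When we pass above a zero from left to right, or above a pole from right to left, $\im L$ decreases by a positive multiple of $2\pi$. Also, $F^{-1/2}$ is conformal at $0$ and $F^{1/2}$ is conformal at $1+y$. Hence $\im L<0$ in $\mathbb H$ near every real point outside $(0,1+y)$, and $\Gamma$ cannot accumulate at such a point. If $\Gamma$ accumulated at a point of $(0,1+y)$, then it would end there. Together with a real segment it would then enclose a domain with $\im L=0$ on the boundary, contrary to the maximum principle. Thus $\Gamma$ tends to infinity.

The function $L_0(t)=L(t)+\pi i(t-(1+y)/2)^2/y$ is bounded for $y/2\le\re t\le y/2+1$, $t\in\mathbb H$, and satisfies $L_0(t+1)-L_0(t)=2\log(1-e^{2\pi it/y})$. Therefore $\im L_0\ll_y 1+|t|$ on $\mathbb H$, and $L_0\ll_y|t|$ for $\im t\ge1$. On $\Gamma$ we have $\im L=0$, and $\re L$ is bounded above, so that $\arg t\to 3\pi/4$ along $\Gamma$. By \eqref{Fshift} and \eqref{Fasy}, $F$ is exponentially small on the horizontal segments from $\Gamma$ to $\mathcal C$. Cauchy's theorem and integration by parts now give
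\[ \sqrt y\,Z(y)=2\im\int_\Gamma F(t)\dd t=2\int_\Gamma F\dd(\im t)=2\int_\Gamma\im t\dd(-F)>0. \qedhere \]
\end{proof}

We can therefore define, for $x>0$,
\[ z(x):=e^{v/x}Z(x), \quad B(x):=\frac{\langle\sin (2\pi t)\rangle_x}{Z(x)}, \quad E(x):=-\frac{\langle\cot (\pi t)\rangle_x}{2Z(x)}, \quad A(x):=Z(x)^2B(1/x). \]

\begin{lem}\label{saddle}
The function $z$ extends to a positive function in $C^\infty[0,\infty)$. The function $E$ is bounded on $(0,2]$, and $E(y)\sim y^{-3/2}/Z(y)$ as $y\to\infty$.
\end{lem}

\begin{proof}
Let $0<x\le1$, $y=1/x$ and $1/12\le\re w\le 11/12$. Substituting $u\mapsto xu$ in \eqref{Fdef}, we get
\begin{equation}\label{semi}
\log F(1/2+yw;1,y)=\log F(w+x/2;1,x)=\Psi(w)/x+R(x,w),
\end{equation}
where $\Psi$ is holomorphic and independent of $x$, $\Psi(1/2)=0$, and
\[ R(x,w)=\int_0^\infty\frac{\sinh((2w-1)u)}{\sinh u}\left(\frac1{xu}-\frac1{\sinh (xu)}\right)\frac{\mathrm{d}u}{u}. \]
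The function $1/\xi-1/\sinh\xi$ vanishes at $0$, and all its derivatives are bounded on $\mathbb{R}$. Hence $R$ is smooth up to $x=0$, with $R\ll x\log(2+|w|)$ and $\partial_x^jR\ll_j\log(2+|w|)$. Letting $x\to0$ in \eqref{Fshift} shows that $\Psi'(w)=2\log(2\sin(\pi w))$. Thus $\Psi(1/6)=-v$, $\Psi'(1/6)=0$ and $\Psi''(1/6)=2\pi\sqrt3$. Since $\frac{\mathrm d}{\mathrm d\tau}\re\Psi(\sigma+i\tau)=-2\arctan(\cot(\pi\sigma)\tanh(\pi\tau))$, there is a $c>0$ with
\begin{equation}\label{descent}
\re\Psi(\sigma+i\tau)\le\Psi(\sigma)-c\min\{\tau^2,|\tau|\} \qquad (1/12\le\sigma\le1/4).
\end{equation}

On the line $w=1/6+i\tau$ we obtain
\[ z(x)=x^{-1/2}\int_{-\infty}^\infty e^{(\Psi(w)+v)/x+R(x,w)}\dd\tau . \]
After differentiating $j$ times under the integral sign, Laplace's method gives a complete asymptotic expansion of $z^{(j)}(x)$ in integer powers of $x$. For $j=0$ it begins with the constant $3^{-1/4}$. Such expansions can be integrated termwise, so the expansion of $z^{(j)}$ is the $j$th formal derivative of that of $z$. Hence all derivatives of $z$ are bounded near $0$, which proves the first claim.

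On the line $t=w+x/2$ the function $\cot(\pi t)$ is bounded, so \eqref{semi} and \eqref{descent} give $\langle\cot(\pi t)\rangle_x\ll e^{-v/x}$. Thus $E$ is bounded on $(0,2]$. For large $y$ we move the contour in $\langle\cot(\pi t)\rangle_y$ to $\re t=N+1/2$, where $N=\lfloor y/6\rfloor$. The new integral is exponentially small by \eqref{descent}. The residues contribute
\[ y^{-1/2}\sum_{n=1}^NF(n;1,y)=y^{-3/2}\sum_{n=0}^{N-1}P_n(1/y)^2=y^{-3/2}(1+O(1/y)) \]
to $E(y)Z(y)$, since $P_n(1/y)\le P_1(1/y)\ll1/y$ for $1\le n\le N$.
\end{proof}

\subsection{The reciprocity formula}

For a rational $x$ let
\[ \kappa(x):=\frac{1}{J(x)}\sum_{N\ge0}P_N(x)^2\sin(2\pi(N+1)x), \]
where the sum is finite. This function is odd and $1$-periodic, and $|\kappa|\le1$. For rational $x>0$ put
\[ H(x):=x^{3/2}e^{h(x)}, \qquad m(x):=Z(x)H(x), \]
so that $\psi=\log(m/z)$. Since $J$ is even and $1$-periodic,
\begin{equation}\label{Hrel}
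H(x)H(1/x)=1, \qquad H(x+1)=H(x)H(1+1/x).
\end{equation}

\begin{prop}\label{recip}
For every rational $x>0$,
\begin{align}
\kappa(x)&=B(x)-\frac1{m(x)}+\frac{E(x)}{J(x)}, \label{R1}\\
m(x)&=A(x)-Z(x)^2\kappa(1/x)+Z(x)^2\frac{E(1/x)}{J(1/x)}. \label{R2}
\end{align}
\end{prop}

\begin{proof}
Let $x=b/a$ in lowest terms, $F=F(\cdot\,;a,b)$, $w_\ell=P_\ell(x)^2$ and $\beta_\ell=\pi\ell x$. Let $0\le n<b$ and $\ell=\lfloor na/b\rfloor$. Computing $F(a+na)$ from \eqref{Fshift} once in steps of $a$ and once in steps of $b$, we find that $P_n(a/b)^2F(a)=w_\ell F(a+na-\ell b)$. Therefore
\[ J(1/x)=\frac ba\sum_{\ell=0}^{a-1}w_\ell\sum_{\substack{a\le t<a+b\\ t\equiv-\ell b\ (\mathrm{mod}\ a)}}F(t). \]
Choose $\mathcal C$ so that $a\mathcal C$ crosses the real axis at $a-1/2$, and apply the residue theorem to $F(t)\cot(\pi(t+\ell b)/a)$ between $a\mathcal C$ and $a\mathcal C+b$. With $\phi=\pi t/a$, the inner sum becomes
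\[ \frac1{2ia}\int_{a\mathcal C}F(t)\left(4\sin^2\phi\,\cot(\phi+\beta_{\ell+1})-\cot(\phi+\beta_\ell)\right)\mathrm{d}t . \]
We have $w_{\ell+1}=4w_\ell\sin^2\beta_{\ell+1}$ and $w_a=0$. The sum of the brackets, with weights $w_\ell$, is therefore
\[ \sum_{\ell=0}^{a-1}4w_\ell(\sin^2\phi-\sin^2\beta_{\ell+1})\cot(\phi+\beta_{\ell+1})-\cot\phi=2\sum_{\ell=0}^{a-1}w_\ell(\sin2\phi-\sin2\beta_{\ell+1})-\cot\phi . \]
Rescaling $t$ by $a$ gives $x^{-3/2}J(1/x)=Z(x)\big((B(x)-\kappa(x))J(x)+E(x)\big)$, which is \eqref{R1}. Formula \eqref{R2} is \eqref{R1} at $1/x$, since $m(x)m(1/x)=Z(x)^2$.
\end{proof}

\begin{lem}\label{wronski}
For all $y>0$,
\begin{equation}\label{omega}
B(y+1)-B(y)=\omega(y):=\frac{Z(1+1/y)}{Z(y)Z(y+1)} .
\end{equation}
The functions $A$ and $B$ extend to functions in $C^\infty[0,\infty)$, and $A(x)-Z(x)^2B(Tx)$ is bounded below by a positive constant on $(0,1]$.
\end{lem}

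\begin{proof}
Let $G=1/H$ and $\tilde\omega(y)=B(y+1)-B(y)$. By \eqref{R1} and \eqref{Hrel}, $G$ is locally bounded away from $0$ and $\infty$. Call $g$ a cluster value at $y$ if $G(y_n)\to g$ for some sequence of distinct rationals $y_n\to y$. In that case $J(y_n)\to\infty$, so \eqref{R1} and the periodicity of $\kappa$ give
\[ G(y_n+1)\to Z(y+1)\left(g/Z(y)+\tilde\omega(y)\right), \qquad G(1/y_n)\to1/g . \]
By \eqref{volume} we have $G(1+1/N)\to e^v$ and $G(N/(N+1))\to e^{-v}$. So there are at least two cluster values at $1$, and hence at every positive rational $y$. By the second relation in \eqref{Hrel}, each of them satisfies
\[ Z(y+1)\left(\frac g{Z(y)}+\tilde\omega(y)\right)=g\,Z(1+1/y)\left(\frac1{gZ(y)}+\tilde\omega(1/y)\right). \]
Both sides are affine in $g$, so their constant terms agree. This proves \eqref{omega} for rational $y$, and by continuity for all $y$.

Now
\[ \omega(y)=e^{vy}\frac{z(y/(y+1))}{z(y)z(1/(y+1))} \qquad\textrm{and}\qquad z(y)=e^{v/y-vy}z(1/y). \]
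Hence $\omega(y)=e^{2vy}\omega_0(1/(1+y))$ with a positive $\omega_0\in C^\infty[0,1]$, and $B(y)=B(y+1)-\omega(y)$ is smooth up to $0$. For $1/(n+1)<x\le1/n$, iterating \eqref{omega} gives
\[ A(x)=Z(x)^2B(1/x-n)+z(x)^2\sum_{i=1}^ne^{-2vi}\omega_0\left(\frac x{1-(i-1)x}\right). \]
The term $i=1$ gives the lower bound. Since $1-(i-1)x\ge1/i$ and $Z(x)=e^{-v/x}z(x)$, every derivative of $A$ is bounded uniformly in $n$. Thus $A$ is smooth up to $0$.
\end{proof}

By Lemmas \ref{saddle} and \ref{wronski}, formula \eqref{R1} bounds $1/m$, and \eqref{R2} bounds $m$. Hence
\begin{equation}\label{mbound}
m(x)\asymp1 \qquad\textrm{and}\qquad H(x)\asymp e^{v/x} \qquad (0<x\le2).
\end{equation}
In this range the last term of \eqref{R2} is $\ll Z(x)x^{3/2}/J(1/x)=m(x)/J(x)$. So the last terms of both \eqref{R1} and \eqref{R2} are $O(1/J(x))$.

\subsection{The heuristic picture}

The following outline is not used in the proofs. Up to small errors, Proposition \ref{recip} expresses $\kappa(x)$ as a M\"obius transform of $\kappa(Tx)$, with coefficients which are smooth in $x$. After $k$ steps, the influence of $\kappa(T^kx)$ on $\kappa(x)$ has been damped by the factor $\Lambda_k^{-2}$. Freezing this value therefore gives a smooth function which approximates $\kappa$ near $\alpha$ to within $\Lambda_k^{-2}$. No better approximation is possible, because the discontinuity of $\kappa$ at $0$ reappears at $p_k/q_k$, damped by the same factor. The exponent of $h^*$ is thus found by comparing $\Lambda_k^{-2}$ with $\delta_k$. At a rational point the errors $1/J$ also contribute. They can be much larger than the jump, and they are responsible for the second branch of $D$.

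\section{Iteration along the Gauss map}\label{sec_gauss}

\subsection{Bounded distortion}

A \emph{chain} of length $k$ with errors $e_j\ge0$ consists of points $x_j\in(0,2]$ and numbers $m_j\asymp1$ for $0\le j<k$, and of numbers $\kappa_j\ll1$ for $0\le j\le k$, such that
\begin{equation}\label{chain}
m_j=A(x_j)-Z(x_j)^2\kappa_{j+1}+O(e_j), \qquad \kappa_j=B(x_j)-1/m_j+O(e_j).
\end{equation}
If the $x_j$ are rational and $1/x_j-x_{j+1}\in\mathbb Z$, then $m(x_j)$ and $\kappa(x_j)$ form a chain with errors $1/J(x_j)$. The functions $A$, $B$ and $Z^2$ are Lipschitz on $[0,2]$. Subtracting the equations of two chains and iterating, we therefore get
\begin{equation}\label{compare}
\kappa_0-\kappa_0'=(-1)^k\Pi_k(\kappa_k-\kappa_k')+O\bigg(\sum_{j<k}\Pi_j\big(|x_j-x_j'|+e_j+e_j'\big)\bigg), \qquad \Pi_j:=\prod_{l<j}\frac{Z(x_l)^2}{m_lm_l'} .
\end{equation}

\begin{prop}\label{distortion}
There is a constant $\rho\in(1/2,1)$ with the following property. Let $u=(a_1,\dots,a_k)$, $k\ge1$, and let $x_k,x_k'\in[0,2]$ be rational. For $j<k$ put $x_j=1/(a_{j+1}+x_{j+1})$ and $x_j'=1/(a_{j+1}+x_{j+1}')$. Then
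\[ |m(x_0)-m(x_0')|\ll\rho^k \qquad\textrm{and}\qquad \prod_{j<k}H(x_j)\asymp\Lambda(u)\gg\rho^{-k}. \]
\end{prop}

\begin{proof}
We have $|x_j-x_j'|\ll2^{j-k}$. The denominator of $x_j$ is $\gg2^{(k-j)/2}$, so $1/J(x_j)\ll2^{j-k}$ by \eqref{trivial}. From
\begin{equation}\label{logZ}
\log Z(x_j)=\log z(x_j)-v(a_{j+1}+x_{j+1})
\end{equation}
we see that $\log (Z(x_j)/Z(x_j'))\ll2^{j-k}$.

For $j\le k-3$ we have $x_{j+1}=Tx_j$, and \eqref{chain} gives
\[ m(x_j)=\big(A(x_j)-Z(x_j)^2B(Tx_j)\big)+\frac{Z(x_j)^2}{m(x_{j+1})}+O(2^{j-k}). \]
By Lemma \ref{wronski} there is a $c>0$ such that, for all but boundedly many of the largest $j$,
\[ H(x_j)^2\,\frac{m(x_{j+1})}{m(x_j)}=\frac{m(x_j)m(x_{j+1})}{Z(x_j)^2}\ge1+c . \]
Together with \eqref{mbound}, this gives $\prod_{j<k}H(x_j)\gg\rho^{-k}$ for some $\rho\in(1/2,1)$. Applying this bound to the initial segments of $u$, we get $\Pi_j\ll\rho^{2j}$ in \eqref{compare}. Hence
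\[ \kappa(x_0)-\kappa(x_0')\ll\sum_{j\le k}\rho^{2j}2^{j-k}\ll\rho^k, \]
and the same bound for $m$ follows from \eqref{R1}. Applied to the final segments of $u$, it shows that $\log(H(x_j)/H(x_j'))\ll\rho^{k-j}$. Thus $\prod_{j<k}H(x_j)\asymp\prod_{j<k}H(x_j')$. For $x_k'=0$ the last product telescopes to $\Lambda(u)$.
\end{proof}

It follows that $m$, and hence $h$, has a limit at every irrational in $(0,1)$. By \eqref{R1} and periodicity, $\kappa$ has a limit at every irrational, and $m$ at every positive irrational. We extend $\kappa$, $m$, $H$ and $h$ by these limits, and put $1/J=0$ at the irrationals. Then \eqref{Hrel}--\eqref{R2}, \eqref{mbound} and Proposition \ref{distortion} hold for real arguments. We also obtain
\begin{equation}\label{quasi}
\Lambda(uu')\asymp\Lambda(u)\Lambda(u'), \qquad J(uu')\asymp J(u)J(u'), \qquad \Lambda_{k+1}\asymp\Lambda_ke^{va_{k+1}} .
\end{equation}

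\subsection{Rational points}

\begin{prop}\label{rational}
Let $r=[0;a_1,\dots,a_k]$ with $a_k\ge2$. Then $h$ and $\kappa$ have one-sided limits at $r$, and
\[ h(r-)-h(r+)\asymp\Lambda_k^{-2}, \qquad \Delta(r)+|\kappa(r)-\kappa(r\pm)|\ll S_k . \]
\end{prop}

\begin{proof}
As $x\to0+$ we have $1/J(x)\to0$, so \eqref{R2} and \eqref{R1} show that $m(0+)$ and $\kappa(0+)$ exist. Also $\kappa(0-)=-\kappa(0+)$. By \eqref{R1} we have $1/H(1\pm)=Z(1)(B(1)\mp\kappa(0+))$, and this equals $e^{\pm v}$ by \eqref{volume}. Hence $\kappa(0+)<0$.

Define $x_j$ from $x_k$ as in Proposition \ref{distortion}, and let $x_k\to0\pm$. By \eqref{R2}, \eqref{R1} and downward induction, all $m(x_j)$ and $\kappa(x_j)$ with $j<k$ converge. The limits form two chains without errors over the points $T^jr$, with terminal values $\pm\kappa(0+)$. The values at the points $T^jr$ themselves form a third chain, with errors $1/J(T^jr)\asymp J_j/J_k$. For any two of these chains $\Pi_j\asymp\Lambda_j^{-2}$. For $j<k$ this follows from Proposition \ref{distortion}, and for $j=k$ we use in addition \eqref{mbound} and \eqref{quasi}.

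The map $x_k\mapsto x_0$ has orientation $(-1)^k$. So \eqref{compare} gives
\[ \kappa(r-)-\kappa(r+)=2|\kappa(0+)|\Pi_k\asymp\Lambda_k^{-2}, \qquad \kappa(r)-\kappa(r\pm)\ll\sum_{j\le k}\Lambda_j^{-2}\frac{J_j}{J_k}=S_k . \]
The claims on $h$ follow from \eqref{R1} and \eqref{mbound}.
\end{proof}

\subsection{A critical sum}

\begin{prop}\label{critical}
Uniformly in $k\ge0$ we have $\sum_{|u|=k}\Lambda(u)^{-2}\asymp1$.
\end{prop}

\begin{proof}
For irrational $y>0$, formulas \eqref{R1} and \eqref{omega} give $1/m(y+1)-1/m(y)=\omega(y)$. By \eqref{Hrel},
\[ m(y)-m(y+1)=Z(1+1/y)H(y)H(y+1)=H(1/y)^{-2}\,m(1+1/y). \]
Let $x\in(0,1)$ be irrational, and sum over $y=n+x$, $n\ge1$. Since $m(y)=Z(y)^2/m(1/y)\to0$ as $y\to\infty$, we get
\[ m(1+x)=\sum_{Tx'=x}H(x')^{-2}\,m(1+x'). \]
Now iterate $k$ times, and use \eqref{mbound} and Proposition \ref{distortion}.
\end{proof}

\section{Smooth local approximations}\label{sec_approx}

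Fix an irrational $\alpha=[0;a_1,a_2,\dots]$, and let $\alpha_j=T^j\alpha$. Put
\[ f:=B-1/m, \qquad N_k:=\{x:|x-\alpha|\le\eta\delta_k\}, \]
where $\eta>0$ is a small absolute constant. Note that $f=\kappa$ at the irrationals, and that $h(x)$ is a smooth function of $x$ and $f(x)$.

\begin{prop}\label{approx}
There are smooth functions $U_k$ on $N_k$, $k\ge0$, such that $U_k(\alpha)=f(\alpha)$ and, with $U_{-1}=0$,
\begin{equation}\label{Uder}
(U_k-U_{k-1})^{(i)}(x)\ll_i\Lambda_k^{-2}q_k^{2i} \qquad (x\in N_k,\ i\ge0).
\end{equation}
Put $W_k=\Lambda_k^{-2}$ if $x$ is irrational, and $W_k=S_k$ if $x$ is rational. Then for $x\in N_k$,
\begin{equation}\label{Uerr}
f(x)-U_k(x)\ll\begin{cases}W_{k+1}&\textrm{if }|x-\alpha|\le q_{k+1}^{-2},\\ W_ke^{-va_{k+1}/2}&\textrm{otherwise.}\end{cases}
\end{equation}
\end{prop}

\begin{proof}
For $x\in N_k$ define $x_0=x$ and $x_{j+1}=1/x_j-a_{j+1}$. We use the partial quotients of $\alpha$ here, even if those of $x$ are different. For $j\ge1$ we have $x_j=-(q_jx-p_j)/(q_{j-1}x-p_{j-1})$. Hence
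\begin{equation}\label{xj}
\frac{x_j}{\alpha_j}=1+O(\eta2^{j-k})\quad(j\le k), \qquad \frac{\mathrm d^ix_j}{\mathrm dx^i}\ll_iq_j^{2i}\quad(j\le k+1,\ i\ge1).
\end{equation}
For small $\eta$ we thus have $\alpha_j/2\le x_j\le2\alpha_j$ for $j\le k$. Starting from the constant $\kappa_{k+1}:=\kappa(\alpha_{k+1})$, define $m_j$ and $\kappa_j$ for $j=k,\dots,0$ by \eqref{chain} without errors. Set $U_k(x):=\kappa_0$.

We first show that this is a chain. With $c_0=\frac12\inf_{(0,2]}m$, we claim that
\begin{equation}\label{close}
|m_j-m(\alpha_j)|\le c_0\rho^{k-j} \qquad (0\le j\le k).
\end{equation}
Assume this for all indices greater than $j$. Apply \eqref{compare} from index $j+1$ onwards, with the chain of $\alpha$ as the first chain. The terminal values agree, and by Proposition \ref{distortion} and the inductive hypothesis $\Pi_n\ll\rho^{2n}$. Therefore
\[ \kappa_{j+1}-\kappa(\alpha_{j+1})\ll\sum_{l=j+1}^k\rho^{2(l-j)}\eta2^{l-k}\ll\eta\rho^{k-j}. \]
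It follows that $m_j-m(\alpha_j)\ll\eta\rho^{k-j}$, with a constant independent of $\eta$. This proves \eqref{close} if $\eta$ is small. From \eqref{close}, \eqref{logZ} and Proposition \ref{distortion} we get
\begin{equation}\label{prod}
\prod_{j\le l<j'}\frac{Z(x_l)}{m_l}\asymp\frac{\Lambda_j}{\Lambda_{j'}}\ll\rho^{j'-j} \qquad (0\le j\le j'\le k).
\end{equation}

Next we prove \eqref{Uder}, which is clear for $k=0$. For $k\ge1$, the functions $U_k$ and $U_{k-1}$ come from two chains of length $k$ without errors over the same points. By \eqref{compare} and \eqref{prod},
\[ U_k-U_{k-1}=(-1)^k\Pi_k\big(\kappa_k-\kappa(\alpha_k)\big), \qquad \Pi_k\asymp\Lambda_k^{-2}. \]
Let $\partial$ denote differentiation with respect to $x_k$, so that $\partial^ix_j\ll_i2^{j-k}$ for $i\ge1$ and $j\le k$. We claim that both chains satisfy $\partial^i\kappa_j\ll_i\rho^{k-j}$ for $i\ge1$. This is clear for $j=k$. For $j<k$, the number $\kappa_j$ is a function of $(x_j,\kappa_{j+1})$ with bounded partial derivatives of every order. Assuming the claim for orders less than $i$, the chain rule gives
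\[ \partial^i\kappa_j=-\frac{Z(x_j)^2}{m_j^2}\,\partial^i\kappa_{j+1}+O_i(\rho^{k-j}). \]
By \eqref{prod} we get $\partial^i\kappa_j\ll_i\sum_{l=j}^k\rho^{2(l-j)}\rho^{k-l}\ll\rho^{k-j}$, as claimed. For $j<k$ the same bound follows for $\partial^i\log m_j$ and, by \eqref{logZ}, for $\partial^i\log Z(x_j)$. Hence $\partial^i\log\Pi_k\ll_i1$ for $i\ge1$, and so $\partial^i(U_k-U_{k-1})\ll_i\Lambda_k^{-2}$ for $i\ge0$. Now \eqref{Uder} follows from \eqref{xj}.

Finally, we compare the chain defining $U_k$ with the chain formed by $m(x_j)$ and $\kappa(x_j)$. Both have length $k+1$ and lie over the same points, so
\[ f(x)-U_k(x)\ll\Lambda_k^{-2}Z(x_k)^2+\sum_{j\le k}\frac{\Lambda_j^{-2}}{J(x_j)} . \]
The sum vanishes if $x$ is irrational. If $x$ is rational, then $J(x_j)\asymp J(x_k)J_k/J_j$ by Proposition \ref{distortion}, and $1/J(x_k)\le e^{-h(x_k)}\ll x_k^{3/2}Z(x_k)$. So the sum is $\ll S_kx_k^{3/2}Z(x_k)$. Since $x_k\le2/a_{k+1}$, we always have $Z(x_k)\ll e^{-va_{k+1}/2}$. If $|x-\alpha|\le q_{k+1}^{-2}$, then $x_{k+1}\ll1$ by \eqref{xj}. In that case $Z(x_k)\asymp\Lambda_k/\Lambda_{k+1}$ and $x_k^{3/2}Z(x_k)\asymp J_k/J_{k+1}$. As $\Lambda_k^{-2}\le S_k$ and $S_{k+1}=\Lambda_{k+1}^{-2}+S_kJ_k/J_{k+1}$, this proves \eqref{Uerr}.
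\end{proof}

\section{Regularity of Zagier's function}\label{sec_h}

\subsection{Pointwise estimates}\label{sec_point}

\begin{proof}[Proof of Theorem \ref{th1}]
Implied constants may depend on $\alpha$ and $s$. If $h^*\in C^s(\alpha)$, then the jump at $p_k/q_k$ is $O(\delta_k^s)$. By Proposition \ref{rational} this means $\Lambda_k^{-2}\ll\delta_k^s$, which is the condition in (i). In the same way, the condition on $\Delta$ in (ii) is necessary.

Conversely, assume that $\Lambda_k^{-2}\ll\delta_k^s$. Let $n=\lfloor s\rfloor$, and let $Q_k$ be the Taylor polynomial of degree $n$ of $U_k-U_{k-1}$ at $\alpha$. By \eqref{Uder}, the $i$th derivative of $U_k-U_{k-1}$ is $\ll_i\delta_k^{s-i}$. Since $n<s$, the series $Q=\sum_kQ_k$ converges to a polynomial. Let $x\in N_K\setminus N_{K+1}$ be irrational, and put $\ell=|x-\alpha|$, so that $\eta\delta_{K+1}<\ell\le\eta\delta_K$. Since $n<s<n+1$,
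\[ U_K(x)-Q(x)\ll\sum_{k\le K}\delta_k^{s-n-1}\ell^{n+1}+\sum_{k>K}\sum_{i=0}^n\delta_k^{s-i}\ell^i\ll\ell^s . \]
If $\ell\le q_{K+1}^{-2}$, then \eqref{Uerr} gives $f(x)-U_K(x)\ll\delta_{K+1}^s\ll\ell^s$. Otherwise it gives
\[ f(x)-U_K(x)\ll(\delta_K/a_{K+1})^s\ll q_{K+1}^{-2s}\le\ell^s . \]
Thus $f(x)=Q(x)+O(|x-\alpha|^s)$ at the irrationals, and hence also for the right limits of $f$. This proves (i).

Under assumption \eqref{Sk} the same argument applies to rational $x$, and gives $h\in C^s(\alpha)$. If $\Delta(r)\ll|r-\alpha|^s$, then $\Lambda_k^{-2}\ll\Delta(p_k/q_k)\ll\delta_k^s$. So $h^*\in C^s(\alpha)$ by (i), and $h(x)-h^*(x)\ll|x-\alpha|^s$. This proves (ii). The formulas for the exponents and the inequality $\hol(h,\alpha)\le\hol(h^*,\alpha)$ follow. The remaining inequality follows from \eqref{Sk}, because
\[ S_k=\Lambda_k^{-1}\sum_{j\le k}(q_j/q_k)^{3/2}\Lambda_j^{-1}\ll\Lambda_k^{-1}. \qedhere \]
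\end{proof}

\begin{remark}
The same estimates decide differentiability. By Proposition \ref{rational}, the condition $\Lambda_k^{-2}=o(\delta_k)$ is necessary. If it holds, then $U_K''=o(1/\delta_K)$ on $N_K$, and the difference quotient of $f$ at an irrational $x\in N_K\setminus N_{K+1}$ is $U_K'(\alpha)+o(1)$. Differentiating \eqref{chain} shows that the numbers $U_K'(\alpha)$ are the partial sums of
\[ \sum_{j\ge0}\left(B'(\alpha_j)+\frac{A'(\alpha_j)-(Z^2)'(\alpha_j)\kappa(\alpha_{j+1})}{m(\alpha_j)^2}\right)\prod_{l<j}\frac1{\alpha_l^2H(\alpha_l)^2}, \]
whose $j$th term is $O(q_j^5/J_j^2)$. So $h^*$ is differentiable at $\alpha$ if and only if $q_k^4q_{k+1}/J_k^2\to0$ and this series converges. The function $h$ is differentiable at $\alpha$ if and only if, in addition, $\Delta(r)=o(|r-\alpha|)$.
\end{remark}

\subsection{Variation}

\begin{proof}[Proof of Theorem \ref{th3}]
The size of the jumps was found in Proposition \ref{rational}. Every rational in $(0,1)$ corresponds to two words. So by \eqref{quasi}, the sum of the jumps in the interval spanned by $I(u)$ is $\gg\Lambda(u)^{-2}\sum_{|u'|\ge2}\Lambda(u')^{-2}$. This is infinite by Proposition \ref{critical}, which proves the last claim.

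Let $\gamma>1$, and put $V_j=(\sum_{|u|=j}\Lambda(u)^{-2\gamma})^{1/\gamma}$. Propositions \ref{distortion} and \ref{critical} give $V_j^\gamma\ll_\gamma\rho^{2j(\gamma-1)}$, so $\sum_jV_j<\infty$. Suppose that the irrationals $x,x'$ share exactly their first $k$ partial quotients. Applying \eqref{compare} with length $k+1$ to their orbits, we get
\[ \psi(x)-\psi(x')\ll\Lambda_{k+1}^{-2}+\sum_{j\le k}\Lambda_j^{-2}|T^jx-T^jx'|, \]
where $\Lambda_j$ refers to $x$. Let $(x,x')$ run through the consecutive pairs of an increasing sequence of irrationals. Each word occurs in the first term at most once, since $x$ is the last point of the sequence in the corresponding cylinder. For a word $u$ of length $j$, the numbers $|T^jx-T^jx'|$ with $x,x'\in I(u)$ sum to at most $1$. By Minkowski's inequality, the $\ell^\gamma$ norm of the increments is $\ll\sum_jV_j$.

To allow rational points in the sequence, it suffices to show that $\sum_r\Delta(r)^\gamma<\infty$. If $r$ has the word $u$, then Proposition \ref{rational} and \eqref{quasi} give $\Delta(r)\ll\sum_{u=u'u''}\Lambda(u')^{-2}J(u'')^{-1}$. So the $\ell^\gamma$ norm of $\Delta$ is $\ll\sum_jV_j(\sum_{u''}J(u'')^{-\gamma})^{1/\gamma}$, which is finite by \eqref{trivial}.
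\end{proof}

\section{The multifractal spectrum}\label{sec_spec}

\subsection{Pressure and Gibbs measures}

We use the following facts from \cite[Chapter 2]{MU}. Let $\varphi$ be a function on the irrationals in $(0,1)$ whose oscillation on cylinders of length $k\ge1$ decays exponentially in $k$, and assume that $\sum_{|u|=1}\sup_{I(u)}e^\varphi<\infty$. Write $\varphi_k=\sum_{j<k}\varphi\circ T^j$. Then the pressure $\mathcal P=\lim_k\frac1k\log\sum_{|u|=k}\sup_{I(u)}e^{\varphi_k}$ is finite. There is an ergodic $T$-invariant probability measure $\mu$, the Gibbs measure, with $\mu(I(u))\asymp_\varphi e^{\varphi_k(x)-k\mathcal P}$ for $x\in I(u)$ and $|u|=k$. In an open, finite-dimensional linear family of such functions the pressure is real analytic, and its derivative in a direction $\varphi'$ is $\int\varphi'\dd\mu$.

By Proposition \ref{distortion}, \eqref{logZ} and \eqref{mbound}, this applies to $\varphi(x)=-2t\log H(x)+2\sigma\log x$ for all $t>0$ and $\sigma\in\mathbb{R}$. The pressure is
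\[ \mathcal P(t,\sigma)=\lim_{k\to\infty}\frac1k\log\sum_{|u|=k}\Lambda(u)^{-2t}q(u)^{-2\sigma}. \]
As a function of $\sigma$ it decreases strictly from $+\infty$ to $-\infty$, and its zero is $\theta(t)$. Hence $\theta$ is real analytic on $(0,\infty)$. The Gibbs measure $\mu_t$ for $\sigma=\theta(t)$ satisfies
\begin{equation}\label{gibbs}
\mu_t(I(u))\asymp_t\Lambda(u)^{-2t}q(u)^{-2\theta(t)}, \qquad \lambda(t):=-\theta'(t)=\frac{\int\log H\dd\mu_t}{\int\log(1/x)\dd\mu_t}\ge\frac12 .
\end{equation}
Both integrals are finite by \eqref{mbound}, and the inequality follows from \eqref{trivial}.

\begin{lem}\label{thetalemma}
The function $\theta$ is continuous, strictly convex and decreasing on $[0,\infty)$. We have $\theta(0)=1$, $\theta(1)=0$, and
\[ \theta(t)=1-\frac{12v}{\pi^2}\,t\log\frac1t+O(t) \qquad (0<t\le1). \]
\end{lem}

\begin{proof}
Clearly $\theta(0)=1$, and Proposition \ref{critical} gives $\theta(1)=0$. For $\beta\ge0$ consider the operator
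\[ \mathcal L_{\beta,\sigma}g(x)=\sum_{n\ge1}e^{-\beta n}(n+x)^{-2\sigma}g\left(\frac1{n+x}\right) \]
on Lipschitz functions on $[0,1]$. The Gauss--Kuzmin operator $\mathcal L_{0,1}$ has the simple eigenvalue $1$, and the rest of its spectrum lies in a smaller disk \cite[Chapter 2]{IK}. The eigenfunction is $1/(1+x)$, and the dual eigenvector is the Lebesgue measure. Near $(0,1)$ we have $\|\mathcal L_{\beta,\sigma}-\mathcal L_{0,1}\|\ll\beta\log(1/\beta)+|1-\sigma|$. By first order perturbation theory, up to errors $O(\beta+(1-\sigma)^2)$ the leading eigenvalue is
\[ \frac1{\log2}\int_0^1\frac{e^{-\beta\lfloor1/x\rfloor}x^{2\sigma-2}}{1+x}\dd x=1+\frac1{\log2}\left(\frac{\pi^2}6(1-\sigma)-\beta\log\frac1\beta\right)+O\big(\beta+(1-\sigma)^2\big). \]
This eigenvalue is the growth rate of $(\mathcal L_{\beta,\sigma}^k1)(0)=\sum_{|u|=k}e^{-\beta(a_1+\dots+a_k)}q(u)^{-2\sigma}$. By \eqref{quasi} we have $\log\Lambda(u)=v(a_1+\dots+a_k)+O(k)$. Taking $\beta=2vt$, we obtain
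\[ \mathcal P(t,\sigma)\log2=\frac{\pi^2}6(1-\sigma)-2vt\log\frac1t+O\big(t+(1-\sigma)^2\big), \]
which gives the asymptotic formula. Convexity follows from H\"older's inequality. It is strict because $\theta$ is analytic and not affine.
\end{proof}

\begin{lem}\label{cantor}
Let $0<t\le1$, $\lambda=\lambda(t)$, $\gamma=\theta(t)+t\lambda$ and $\tau\ge1$. There is a Borel probability measure $\nu$ on the irrationals in $(0,1)$ which vanishes on all sets of dimension less than $\gamma/\tau$, such that $\nu$-almost every $\alpha$ satisfies
\begin{enumerate}
\item[(i)] $\Lambda_k\ge q_k^{\lambda-o(1)}$ as $k\to\infty$,
\item[(ii)] $\Lambda_k=q_k^{\lambda+o(1)}$ and $\delta_k=q_k^{-2\tau+o(1)}$ along a subsequence.
\end{enumerate}
\end{lem}

\begin{proof}
Constants may depend on $t$ and $\tau$. By convexity $0<\gamma\le1$. Let $\chi=\int\log(1/x)\dd\mu_t$. By the theorems of Birkhoff and Egorov, there is a set $X$ with $\mu_t(X)>0$ on which $\log q_n=\chi n+o(n)$ and $\log\Lambda_n=\lambda\chi n+o(n)$ uniformly. By \eqref{gibbs}, a cylinder of length $n$ which meets $X$ has measure $e^{-2\gamma\chi n+o(n)}$.

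Choose positive integers $n_i$ such that $n_{i+1}\ge i\sum_{l\le i}(n_l+M_l)$, where $M_l=\lceil e^{2(\tau-1)\chi n_l}\rceil$. Let $\nu$ be the distribution of the number with partial quotients $u_1,c_1,u_2,c_2,\dots$, chosen independently as follows. The word $u_i$ consists of the first $n_i$ partial quotients of a point with distribution $\mu_t(\,\cdot\mid X)$. The integer $c_i$ is uniform in $[M_i,2M_i)$.

Suppose that the index $k$ lies $n$ places after $c_i$, where $0\le n\le n_{i+1}$. Let $I_k$ be the cylinder of length $k$ which contains $\alpha$. By \eqref{quasi}, up to uniform errors $o(n_i+n)$,
\[ \log q_k=(2\tau-1)\chi n_i+\chi n, \qquad -\log\nu(I_k)\ge2(\gamma+\tau-1)\chi n_i+2\gamma\chi n, \]
and $\log\Lambda_k=\lambda\chi(n_i+n)+vc_i$. This gives (i), and (ii) along the indices with $n=n_{i+1}$, which we call terminal. Since $(\gamma+\tau-1)/(2\tau-1)\ge\gamma/\tau$, we always have $\nu(I_k)\le q_k^{-2\gamma/\tau+o(1)}$. If $k$ is not terminal, then $q_{k+1}=q_k^{1+o(1)}$. If $k$ is terminal, then $\nu(I_k)\le q_k^{-2\gamma+o(1)}$ and $q_k^2M_{i+1}=q_k^{2\tau+o(1)}$.

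Let $Y$ be an interval of small length $\ell$. To each $\alpha\in Y$ produced by the construction we assign the cylinder $I_k$ with $q_{k+1}^{-2}<\ell\le q_k^{-2}$. It has diameter at least $\ell/2$, and $k\ll\log(1/\ell)$. So only $O(\log(1/\ell))$ cylinders occur. If $k$ is not terminal, then $\nu(I_k)\le\ell^{\gamma/\tau-o(1)}$. If $k$ is terminal, then the mass of $I_k$ is shared equally by $M=M_{i+1}$ cylinders of diameter $\asymp q_k^{-2}M^{-2}\ll\ell$. Hence
\[ \nu(Y\cap I_k)\ll\nu(I_k)\min\{1,\ell q_k^2M\}\le\nu(I_k)(\ell q_k^2M)^{\gamma/\tau}\le\ell^{\gamma/\tau-o(1)} . \]
Thus $\nu(Y)\le\ell^{\gamma/\tau-o(1)}$ uniformly in $Y$, and the mass distribution principle finishes the proof.
\end{proof}

\subsection{Dimension of the level sets}

\begin{proof}[Proof of Theorem \ref{th2}]
\textbf{The functions $d$ and $D$.} For $c\in\{0,3/2\}$ let $t_c$ be the solution of $\theta(t)=ct$. Then $d_c(s)$ is a minimum over $0\le t\le t_c$, and $0\le d_c(s)\le st_c$. We have $t_0=1$. Also $t_{3/2}\le1/2$, since $\theta(t)\le1-t/2$ by \eqref{gibbs}. As $\theta'(0+)=-\infty$, the minimum is attained at a positive $t$. Hence $d_c$ is continuous, strictly increasing and less than $1$.

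Let $s_0=\lambda(1)\ge1/2$. For $s\le s_0$ the minimum defining $d(s)$ is attained at $t=1$, so $d(s)=s\ge d_{3/2}(2s)$. In particular $s_0<1$. For $s>s_0$ it is attained at the solution $t$ of $\lambda(t)=s$, and $d'(s)=t$ decreases strictly to $0$. For large $s$ the constraint $t\le t_{3/2}$ is therefore irrelevant, and $d_{3/2}(2s)=d(2s-3/2)\ge d(s)$. Finally, Lemma \ref{thetalemma} gives
\[ 1-d(s)=\max_{0<t\le1}t\left(\frac{12v}{\pi^2}\log\frac1t-s+O(1)\right)\asymp\exp\left(-\frac{\pi^2s}{12v}\right) \]
for large $s$, and $\pi^2/(12v)=\pi^3/(6\V)$.

\medskip
\noindent\textbf{Upper bounds.} Fix $s>0$, and put
\[ w_1(u)=\min\{q(u)^{-2},\Lambda(u)^{-2/s}\}, \qquad w_2(u)=\min\{q(u)^{-2},J(u)^{-1/s}\}. \]
Let $\sigma>d_0(s)$, and let $t$ be the minimizer. Then $\sigma-st>\theta(t)\ge0$ and $w_1^\sigma\le\Lambda^{-2t}q^{-2(\sigma-st)}$, so $\sum_uw_1(u)^\sigma<\infty$. In the same way, $w_2^\sigma\le J^{-2t}q^{-2(\sigma-2st)}$ shows that $\sum_uw_2(u)^\sigma<\infty$ for $\sigma>d_{3/2}(2s)$.

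Let $\mathcal E$ be the set of $\alpha$ such that $\delta_k\le\Lambda_k^{-2/s}$ for infinitely many $k$. For these $k$ we have $\delta_k\le w_1(a_1,\dots,a_k)$, so $\dim\mathcal E\le d(s)$ by the Hausdorff--Cantelli lemma. By Theorem \ref{th1}, $\mathcal E$ contains all irrationals with $\hol(h^*,\alpha)<s$.

Now let $\alpha\notin\mathcal E$ be irrational with $\hol(h,\alpha)<s$, and allow constants to depend on $\alpha$ and $s$. Then $\Lambda_j^{-2/s}\ll q_j^{-2}$ for all $j$. Condition \eqref{Sk} fails for some exponent less than $s$, so $S_k\ge(k+1)\delta_k^s$ for infinitely many $k$. For such a $k$, choose $j\le k$ so that $q_j^3/J_j$ is maximal. Then
\[ \delta_k^s\le\frac{q_j^3}{J_jJ_k}. \]
If $s\ge3/2$, then $q_j^3/J_j=q_j^{3/2}/\Lambda_j\ll1$, and so $\delta_k\ll w_2(a_1,\dots,a_k)$. If $s<3/2$, write $(a_1,\dots,a_k)=u'u''$ with $|u'|=j$. The maximality of $q_j^3/J_j$ gives $J(u'')\gg q(u'')^3\ge q(u'')^{2s}$, and hence
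\[ \delta_k\ll\Lambda(u')^{-2/s}J(u'')^{-1/s}\ll w_1(u')w_2(u''). \]
In both cases $\delta_k\ll w_1(u')w_2(u'')$ for some splitting of the word. The $\sigma$th powers of these products are summable over all pairs $(u',u'')$ if $\sigma>D(s)$. Thus $\dim\{\hol(h,\cdot)<s\}\le D(s)$. By the continuity of $d$ and $D$, for every $s\ge0$,
\begin{equation}\label{upper}
\dim\{\hol(h^*,\cdot)\le s\}\le d(s), \qquad \dim\{\hol(h,\cdot)\le s\}\le D(s).
\end{equation}

\medskip
\noindent\textbf{Lower bounds.} We may assume that $s>0$. Let $(c,s')$ be $(0,s)$ or $(3/2,2s)$. Let $t$ be the minimizer for $d_c(s')$, and put $\lambda=\lambda(t)$ and $\tau=(\lambda+c)/s'$. Either $t<t_c$ and $\tau=1$, or $t=t_c$ and $\tau\ge1$. In both cases $(\theta(t)+t\lambda)/\tau=d_c(s')$. Let $\nu$ be the measure from Lemma \ref{cantor}. It vanishes on sets of dimension less than $d_c(s')$, and by Theorem \ref{th1} we have
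\[ \hol(h,\alpha)\le\hol(h^*,\alpha)\le\lambda/\tau \qquad \textrm{for $\nu$-almost every }\alpha . \]
If $c=0$, then $\lambda/\tau=s$. If $c=3/2$ and $\lambda\le3/2$, then $\lambda/\tau\le(\lambda+3/2)/(2\tau)=s$.

It remains to consider $c=3/2$ and $\lambda>3/2$. By Lemma \ref{cantor} (i), the series $\sum_jq_j^3/J_j$ converges $\nu$-almost everywhere. After restricting $\nu$ to a set of positive measure, we may assume that its sum is at most a constant $C$. Then $S_k\le C/J_k$. For a positive integer $n$ let $\tilde\alpha=1/(n+\alpha)$ and $r_k=1/(n+p_k/q_k)$. By \eqref{R2} and Proposition \ref{rational},
\[ m(r_k)-m(r_k+)=Z(r_k)^2\,\frac{E(n+p_k/q_k)+O(C)}{J_k}. \]
Since $E(y)\to\infty$ by Lemma \ref{saddle}, we can fix $n$, depending only on $C$, such that $\Delta(r_k)\gg_n1/J_k$. Also $|\tilde\alpha-r_k|\asymp_n\delta_k$. Theorem \ref{th1} and Lemma \ref{cantor} (ii) now give $\hol(h,\tilde\alpha)\le(\lambda+3/2)/(2\tau)=s$. We replace $\nu$ by its image under the bi-Lipschitz map $\alpha\mapsto\tilde\alpha$.

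Choosing the value of $c$ which attains the maximum in $D(s)$, we have found a nonzero measure on $\{\hol(h,\cdot)\le s\}$ which vanishes on all sets of dimension less than $D(s)$. By \eqref{upper} and the strict monotonicity of $D$, it vanishes on $\{\hol(h,\cdot)\le s-1/N\}$ for every $N$. It is therefore carried by $\{\hol(h,\cdot)=s\}$, and this set has dimension $D(s)$. The same argument with $c=0$ applies to $h^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Each of the sets $\{\hol(h,\cdot)\le n\}$ has dimension less than $1$, and hence measure zero. For each $n$, the irrationals $\alpha$ with $|\alpha-r|<\Delta(r)^n$ for some rational $r$ within distance $1/n$ of $\alpha$ form a dense, relatively open set, since $\Delta(r)>0$. On the intersection of these sets the exponent is $0$, by Theorem \ref{th1}. The set where $h$ is not differentiable lies between $\{\hol(h,\cdot)<1\}$ and $\{\hol(h,\cdot)\le1\}$, so its dimension is $D(1)>D(1/2)=1/2$. Finally, \eqref{trivial} gives $S_k\le q_k^{-2}\sum_{j\le k}q_j\ll1/q_k$. If $\alpha$ is badly approximable, this is \eqref{Sk} with $s=1/2$.
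\end{proof}

\end{document}
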